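\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fJ}{\mathfrak J}

\title{Artin's criteria without excellence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a necessary and sufficient form of Artin's algebraicity criterion over every noetherian ring. The only change to the axioms is that formal objects must be effective, \'etale-locally, along all ideals and not only along maximal ones. Adding a Mayer--Vietoris axiom and a boundedness condition, we obtain a criterion over an arbitrary ring for quasi-separated stacks with affine stabilizers. Examples show that none of these additions can be left out.
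\end{abstract}
\maketitle

\section{Introduction}
Let $A$ be a ring and let $X$ be a category fibered in groupoids over affine $A$-schemes. To show that $X$ is algebraic one has to produce smooth charts. Artin's method is to construct a formally versal deformation of a point, make it effective, and approximate it by a family of finite type. The last step uses Artin approximation. For this reason the criteria of \cite{Art69,Art74,CdJ,Hall,HRartin,Lur,Stacks} assume that $A$ is noetherian and excellent, or at least a $G$-ring. The same hypothesis enters, through N\'eron--Popescu desingularization, in the gluing theorems of Hall and Rydh for flat Mayer--Vietoris squares \cite[Thms.~A and B(4)]{HRmv}.

De Jong asked whether excellence is really needed in Artin's criterion, and indicated that the axioms as they stand should fail without it \cite{dJ}. They do fail (Example~\ref{E:classical}). We show, however, that the hypothesis on $A$ can be traded for a hypothesis on $X$ that every algebraic stack satisfies.

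\begin{definition}\label{D:eff}
An \emph{adic pair} $(R,J)$ is an $A$-algebra $R$ with a finitely generated ideal $J$ such that $R=\varprojlim R/J^n$. An \emph{\'etale cover} of it is an $R$-algebra $R'$ such that $(R',JR')$ is an adic pair and each $R/J^n\to R'/J^nR'$ is \'etale and faithfully flat. A \emph{formal object} is an object of $\varprojlim X(R/J^n)$. We say that $X$ is \emph{locally effective} on $(R,J)$ if the following hold.
\begin{enumerate}[label=(\alph*)]
\item Every formal object comes, on some \'etale cover $R'$, from an object of $X(R')$.
\item Let $x,y\in X(R)$. Every isomorphism between their formal objects comes, on some \'etale cover, from an isomorphism between $x$ and $y$. Two isomorphisms $x\to y$ that agree formally agree on some \'etale cover.
\end{enumerate}
\end{definition}

This holds, for instance, if $X(R)\to\varprojlim X(R/J^n)$ is an equivalence. The remaining axioms are the usual ones.
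\begin{itemize}
\item[(S)] $X$ is a stack for the \'etale topology.
\item[(L)] $X$ commutes with filtered colimits of $A$-algebras.
\item[(H)] If $B\to C\leftarrow C'$ are maps of $A$-algebras and $C'\to C$ is surjective with nilpotent kernel, then $X(B\times_CC')\to X(B)\times_{X(C)}X(C')$ is an equivalence.
\item[($\Pi$)] If $B$ is a finitely presented $A$-algebra and $(B_i\to B)$ is a family of square-zero extensions, then $X$ takes the fiber product of the $B_i$ over $B$ to the fiber product of the $X(B_i)$ over $X(B)$.
\end{itemize}

\begin{maintheorem}\label{MT:noeth}
Let $A$ be a noetherian ring. Then $X$ is an algebraic stack, locally of finite type over $A$, if and only if it satisfies \textup{(S), (L), (H), ($\Pi$)} and is locally effective on every adic pair $(R,J)$ with $R/J$ of finite type over $A$.
\end{maintheorem}

Nothing is assumed about the diagonal, the stabilizers, the dimension or the characteristic. Condition ($\Pi$) holds when infinitesimal automorphisms, deformations and obstructions are given by coherent functors, since these preserve products. Thus Theorem~\ref{MT:noeth} is Hall's criterion \cite[Thm.~A]{Hall} with excellence deleted and with the effectivity axiom extended from maximal ideals to all ideals. The extension is a natural one, as Grothendieck's existence theorem holds over every adic noetherian ring. The \'etale covers in Definition~\ref{D:eff} are needed for necessity when stabilizers are not affine; see the discussion after \cite[Cor.~1.5]{HRtann}.

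Over a ring that is not noetherian, two more conditions appear.

\begin{definition}\label{D:MV}
We say that $X$ has \emph{Mayer--Vietoris gluing} if
\[
X(D)\to X(D/K)\times_{X((D/K)[1/t])}X(D[1/t])
\]
is an equivalence for every $t\in A$, every $A$-algebra $D$ and every ideal $K\subseteq D$ on which $t$ acts bijectively. We say that $X$ is \emph{bounded} if some finitely presented affine $A$-scheme maps to $X$ surjectively on points. It is \emph{locally bounded} if it is a union of bounded open substacks.
\end{definition}

In the language of \cite{HRmv}, the squares in this definition are tor-independent Mayer--Vietoris squares in which the neighborhood is a closed immersion.

\begin{maintheorem}\label{MT:general}
Let $A$ be any ring. Assume that the diagonal of $X$ is representable, quasi-compact and quasi-separated, and that $X$ has affine stabilizers. Then $X$ is an algebraic stack, locally of finite presentation over $A$, if and only if it satisfies \textup{(S), (L), (H), ($\Pi$)}, is locally effective on every adic pair, has Mayer--Vietoris gluing and is locally bounded.

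Local boundedness may be omitted if the primes of $A$ satisfy the descending chain condition, for example if $A$ has finite dimension.
\end{maintheorem}

Neither new condition can be dropped in general (Examples~\ref{E:bounded} and~\ref{E:MV}). Both theorems are local on the base, so they extend to base schemes. Theorem~\ref{MT:noeth} is deduced from the following statement, which involves no descent and no representability.

\begin{maintheorem}\label{MT:charts}
Let $A$ be noetherian. Assume that $X$ satisfies \textup{(L), (H), ($\Pi$)}, and that Definition~\ref{D:eff}\textup{(a)} holds whenever $R/J$ is of finite type over $A$. Let $T\to X$ be a morphism with $T$ affine and of finite type. Then there are an affine \'etale cover $T'\to T$ and a factorization $T'\hookrightarrow W\to X$, where $W$ is affine of finite type, $T'\hookrightarrow W$ is a closed immersion and $W\to X$ is formally smooth. If no \'etale covers are needed in Definition~\ref{D:eff}\textup{(a)}, then one can take $T'=T$.
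\end{maintheorem}

Over an excellent base, Theorem~\ref{MT:charts} follows from Artin algebraization for pairs, due to Alper, Hall, Halpern-Leistner and Rydh \cite[Thm.~1.1]{AHHR}. We use their method only over artinian subquotients of $A$.

The idea of the proof is as follows. A formal chart along $V(t)\subseteq\Spec A$ that is effective factors through some $\Spec Q\to X$ of finite type. Without excellence there may be no algebraic chart that factors through $\Spec Q$. So we enlarge $\Spec Q$, by applying effectivity again, this time along all of $\Spec Q$. Inductively we can make $\Spec Q$ smooth over $X$ away from $V(t)$. An explicit construction then glues the smooth part over $D(t)$ to the formal chart along $V(t)$.

That construction is a version, relative to $X$, of Elkik's Newton lemma \cite[Lem.~1]{Elk} and of the desingularization lemma in the proof of Popescu's theorem \cite[Tag 07CT]{Stacks}. The use of extensions to detect smoothness is due to Flenner \cite{Fle} and Hall \cite{Hall}. The use of products to obtain openness of versality comes from \cite{Hall} and \cite[Tag 0CXR]{Stacks}.

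\subsection*{Overview}
Section~\ref{S:prelim} builds a substitute for the naive cotangent complex, and Section~\ref{S:examples} contains the examples. The gluing of charts is carried out in Section~\ref{S:gluing}. Section~\ref{S:formal} treats formal neighborhoods and the artinian case. The three theorems are proved in Section~\ref{S:main}.

\section{Preliminaries}\label{S:prelim}
In this section $X$ satisfies (L) and (H), and we use the formalism of \cite[\S\S1--3]{Hall}.

An \emph{$X$-algebra} is an $A$-algebra $B$ with an object of $X(B)$. A map of $X$-algebras is a map of $A$-algebras together with an isomorphism between the image of the first object and the second. Any algebra over an $X$-algebra is given the induced structure. By (L), the structure on a filtered colimit descends to a finite stage, and a map from a finitely presented $X$-algebra to such a colimit factors through a finite stage.

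A \emph{thickening} is a surjection of $X$-algebras with nilpotent kernel. An \emph{extension} is one with square-zero kernel. By (H), the fiber product of rings along a thickening is a fiber product of $X$-algebras.

For an $X$-algebra $P$ and a $P$-module $M$, let $\Der_X(P,M)$ be the module of sections of the trivial extension $P[M]\to P$. We call its elements \emph{derivations}. Each has an underlying $A$-derivation $P\to M$. If $C'\to C$ is an extension with kernel $M$, then the lifts of a map $P\to C$ to $C'$, if there are any, form a torsor under $\Der_X(P,M)$.

An $X$-algebra is \emph{formally smooth} if each of its extensions has a section. By (H), this is equivalent to the lifting property along all thickenings. A \emph{chart} of $X$ is a formally smooth $X$-algebra that is finitely presented over $A$. We write $X_{A'}$ for the restriction of $X$ to $A'$-algebras. Charts are stable under base change $A\to A'$, and smooth algebras over charts are charts.

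\begin{definition}\label{D:pres}
A \emph{presentation} of an $X$-algebra $B$ is an extension $P\to B$, with finitely generated kernel $J$, such that
\begin{enumerate}[label=(\alph*)]
\item $P$ maps over $B$ to every extension of $B$; and
\item on $B$-modules, $\Der_X(P,-)=\Hom_B(F,-)$ with $F$ free of finite rank.
\end{enumerate}
We write $d\colon P\to F$ for the universal derivation.
\end{definition}

If $X=\Spec A$ and $B=A[u]/I$, one can take $P=A[u]/I^2$. Then $J\to F$ is the naive cotangent complex.

\begin{lemma}\label{L:pres}
If $X$ satisfies \textup{($\Pi$)}, then every finitely presented $X$-algebra $B$ has a presentation.
\end{lemma}
\begin{proof}
Let $C\to B$ be an extension. By (L), its structure descends to a finitely generated subalgebra that surjects onto $B$. The kernel of this surjection is finitely generated. So every extension receives a map from one with finitely generated kernel. The latter form a set up to isomorphism, and by ($\Pi$) their product over $B$ is an extension. Applying the first remark to this product, we get an extension $P_0\to B$, with finitely generated kernel $N$, that satisfies (a).

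For any extension $C\to B$, the functor $\Der_X(C,-)=\Hom_{/B}(C,B[-])$ on $B$-modules is left exact by (H) and preserves products by ($\Pi$). It is therefore $\Hom_B(\Omega_C,-)$ for a $B$-module $\Omega_C$ \cite{Wat}. There is an exact sequence
\[
\ker(C\to B)\to\Omega_C\to\Omega_B\to0.
\]
Since $P_0$ is of finite type, (L) shows that the universal map $P_0\to B[\Omega_{P_0}]$ factors through $B[M]$ for a finitely generated submodule $M$. Hence $\Omega_{P_0}$ is finitely generated.

Choose a surjection $F\to\Omega_{P_0}$ with $F$ free of finite rank, and put
\[
P=P_0\times_{B[\Omega_{P_0}]}B[F],\qquad J=\ker(P\to B)=N\times_{\Omega_{P_0}}F.
\]
The projection $\pi\colon P\to P_0$ shows that $P$ satisfies (a). The other projection induces a map $\Omega_P\to F$, and we claim that it is bijective. The maps $J\to\Omega_P$ and $J\to F$ both have cokernel $\Omega_B$. So it suffices to show that the kernel of the second lies in the kernel of the first. That kernel is $N_0\times0$, where $N_0=\ker(N\to\Omega_{P_0})$.

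Choose a map $s\colon P_0\to P$ over $B$. Every derivation from $P_0$ to a $B$-module kills $N_0$. Applying this to $\pi s-\mathrm{id}$ and to $P_0\to P\to B[F]$ gives $s(n)=(n,0)$ for $n\in N_0$. Hence $(n,0)$ maps to zero in $\Omega_P$, which proves the claim and (b).

Finally, $\mathrm{id}-s\pi$ is a derivation $P\to J$, so it factors through $F$. Thus $J$ is generated by $s(N)$ and the image of $F$.
\end{proof}

\emph{For the rest of this section, and in Sections~\ref{S:gluing} and~\ref{S:formal}, we assume that $X$ satisfies \textup{(L)} and \textup{(H)} and that every finitely presented $X$-algebra has a presentation.} Condition ($\Pi$) is used only through this assumption.

\begin{lemma}\label{L:basic}
Let $P\to B$ be a presentation of a finitely presented $X$-algebra.
\begin{enumerate}
\item\label{LI:bc} It remains a presentation after a base change $A\to A'$, after adjoining finitely many variables, and after inverting an element.
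\item\label{LI:lift} A surjection of $X$-algebras $C\to P$ has a section if $C\to B$ is an extension.
\item\label{LI:open} The set $U$ of primes $\fq$ such that $d\colon J\otimes\kappa(\fq)\to F\otimes\kappa(\fq)$ is injective is open. For $u\in B$, the algebra $B[1/u]$ is a chart if and only if $J[1/u]\to F[1/u]$ has a retraction, if and only if $D(u)\subseteq U$. If every extension of $B$ by $\kappa(\fq)$ splits, then $\fq\in U$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \eqref{LI:bc}, pull an extension of the new algebra back to $B$ and map $P$ to the pullback. This gives (a), and (b) is clear.

For \eqref{LI:lift}, choose a map $P\to C$ over $B$. The composite $P\to C\to P$ differs from the identity by a derivation $P\to J$. By (b), this lifts to a derivation $P\to\ker(C\to B)$, which we use to correct the chosen map.

For \eqref{LI:open}, $B$ is a chart exactly when $P\to B$ splits, that is, when some derivation $P\to J$ is the identity on $J$. As $J$ is finitely generated and $F$ is free, $J\to F$ has a retraction exactly when it is injective on fibers, and this is an open condition. For the last statement, push $P$ out along a map $J\to\kappa(\fq)$. A splitting of the resulting extension shows that this map extends to $F$.
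\end{proof}

A \emph{subquotient} of $A$ is a ring $A'=S^{-1}(A/I)$. It is the filtered colimit of the rings $A_\lambda=(A/I_0)[1/s]$, where $s\in S$ and $I_0\subseteq I$ is finitely generated.

\begin{lemma}\label{L:spread}
Every finitely presented $X_{A'}$-algebra has the form $B\otimes_AA'$ for a finitely presented $X$-algebra $B$. In particular, $X_{A'}$ inherits the standing assumptions. If $B$ is a finitely presented $X$-algebra and $B\otimes A'$ is a chart of $X_{A'}$, then $B\otimes A_\lambda$ is a chart of $X_{A_\lambda}$ for large $\lambda$.
\end{lemma}
\begin{proof}
The first two statements follow from (L) and Lemma~\ref{L:basic}\eqref{LI:bc}. For the last, let $P\to B$ be a presentation. By (L), a section of $P\otimes A'\to B\otimes A'$ descends to some $A_\lambda$.
\end{proof}

\begin{lemma}\label{L:fp}
Let $W$ be a formally smooth $X$-algebra of finite type. If $W/\mathfrak n$ is finitely presented for a finitely generated nilpotent ideal $\mathfrak n$, then $W$ is a chart.
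\end{lemma}
\begin{proof}
Write $W$ as a filtered colimit of finitely presented algebras $W_\lambda$ with surjective transition maps. For large $\lambda$, the map $W_\lambda\to W$ is a map of $X$-algebras with nilpotent kernel. It then has a section, so $W$ is a retract of $W_\lambda$ and is finitely presented.
\end{proof}

\begin{lemma}\label{L:thicken}
Let $I\subseteq A$ be a finitely generated ideal with $I^2=0$. Every chart $R$ of $X_{A/I}$ is of the form $R'/IR'$ for a chart $R'$ of $X$.
\end{lemma}
\begin{proof}
Let $P\to R$ be a presentation of $R$ as an $X$-algebra, with kernel $J$. The extension $P/IP\to R$ has a section. Let $R'=P\times_{P/IP}R\subseteq P$. Since $P=R'+J$ and $IJ=0$, the kernel of $R'\to R$ is $IP=IR'$. In particular, $R'$ is of finite type.

By Lemma~\ref{L:fp}, it remains to split an extension $C\to R'$, with kernel $M$. Filtering $M$, we may assume that $IM=0$. Then $C\to R$ has square-zero kernel $M+IC$, so there is a map $R'\to P\to C$ over $R$. The composite $R'\to C\to R'$ is the identity modulo $IR'$. It is therefore also the identity on $IR'$, and so is an automorphism.
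\end{proof}

\section{Three examples}\label{S:examples}
Each example is a subfunctor $X\subseteq\Spec A$, with $A$ local, and we write $T\in X$ if $X(T)\neq\emptyset$. In each case membership is insensitive to nilpotent ideals, so (H) and ($\Pi$) hold and $X\to\Spec A$ is formally \'etale. Also, (S) and (L) hold, the residue field belongs to $X$, and $A\notin X$. Such an $X$ is not algebraic, for otherwise it would be an open subscheme containing the closed point.

\begin{example}[Effectivity at maximal ideals is not enough]\label{E:classical}
By \cite{Hei}, there is a noetherian local unique factorization domain $(A,\fm)$ with $\widehat A=\mathbb C[[x,y,z]]/(xy)$. Choose $x_0,y_0\in A$ congruent to $x,y$ modulo $\fm^2\widehat A$. Declare that $T\in X$ if, for every map from $T$ to an absolutely integrally closed local domain $V$, we have $x_0\in\fm^2V$ or $y_0\in\fm^2V$.

Every fppf cover of such a $V$ has a section, so $X$ is an fppf sheaf. It satisfies (L): if no term of a filtered system lies in $X$, then an ultraproduct of witnesses is a witness for the colimit. Every $\widehat A$-algebra lies in $X$, because $x$ or $y$ vanishes in $V$. So does every $T$ with $\fm T=T$. Hence every complete noetherian local $A$-algebra lies in $X$.

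On the other hand, the henselization $A^h$ is a normal domain. Let $V$ be its absolute integral closure, which is local. If $x_0\in\fm^2V$, then $x_0$ is integral over $\fm^2A^h$. This is false, as one sees in $\widehat A/(y)=\mathbb C[[x,z]]$. The same applies to $y_0$, so $A\notin X$. Thus $X$ satisfies all the axioms of \cite[Thm.~A]{Hall} and is not algebraic.
\end{example}

In the next two examples, $A$ is a valuation ring that is not a field and has no prime of height one. For each nonzero $a\in A$, we can then choose a nonzero $a_\infty\in\bigcap_na^nA$.

\begin{example}[Boundedness is needed]\label{E:bounded}
Declare that $T\in X$ if $aT=0$ for some nonzero $a\in A$. If $(R,J)$ is an adic pair and $aR\subseteq J$, then $a_\infty R=0$. So $X$ is locally effective. It has Mayer--Vietoris gluing, because in Definition~\ref{D:MV} the ring $D$ embeds in $D/K\times D[1/t]$.
\end{example}

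\begin{example}[Mayer--Vietoris gluing is needed]\label{E:MV}
Fix a nonzero $t$ in the maximal ideal. Declare that $T\in X$ if $a(1-ts)=0$ for some nonzero $a\in A$ and some $s\in T$. Then $X$ is bounded, by $A[1/t]\times A/t$. Suppose that $(R,J)$ is an adic pair and that $a(1-ts)\in J$. Cover $\Spec R/J$ by $D(t)$ and $D(1-ts)$. On the first completed piece $t$ is a unit, and the second is killed by $a_\infty$. So $X$ is locally effective.
\end{example}

\section{Gluing of charts}\label{S:gluing}
The next proposition glues a chart over $D(t)$ to charts over the infinitesimal neighborhoods of $V(t)$. The ring $A$ is arbitrary.

\begin{proposition}\label{P:glue}
Let $t\in A$. Let $Q$ be a finitely presented $X$-algebra such that $Q[1/t]$ is a chart, and let $P\to Q$ be a presentation. Let $B$ be a quotient of $Q$ with bounded $t$-power torsion. Suppose that for every $N\geq1$ there are a $Q$-algebra $R_N$ that is a chart of $X_{A/t^N}$ and a $Q$-algebra map $R_N\to B/t^NB$. Then there are a $P$-algebra $W$ that is a chart of $X$ and a $P$-algebra map $W\to B$.
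\end{proposition}
\begin{proof}
\emph{Step 1: a matrix.}
Let $f$ be a column of $m$ generators of $J=\ker(P\to Q)$. The map $d\colon J\to F$ has a retraction after inverting $t$. So there are $c\geq0$ and $\rho\colon F\to J$ with $\rho\circ d=t^c$ on $J$. Write $\rho=\sum_kf_k\partial_k$, and view each $\partial_k\colon F\to Q$ as a derivation $P\to Q$. Let $E$ be an $m\times m$ matrix over $P$ that lifts $(\partial_kf_j)_{j,k}$. Then
\begin{equation}\label{E:matrix}
Ef=t^cf,\qquad E^2\equiv t^cE\pmod J,
\end{equation}
where the second relation follows by applying the $\partial_l$ to the first. These relations persist when we adjoin variables or invert an element.

Choose $e\geq0$ such that $t^e$ kills the $t$-power torsion of $B$. Put $N=2c+2+e$ and $R=R_N$.

\emph{Step 2: equations for $R$.}
We adjoin variables to $Q$ so that $Q\to R$ becomes surjective. Since $B\to B/t^NB$ is surjective, this can be done compatibly with the maps to $B$. The ideal $\fa=\ker(P\to R)$ is finitely generated. Put $L=\fa/(\fa^2+t^NP)$.

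The extension $P/(\fa^2+t^NP)\to R$ splits, which gives a derivation $P\to L$ inducing the identity of $L$. So $d\colon L\to F\otimes R$ is split injective, and $L$ is projective. Choose $L'$ with $L\oplus L'=R^r$. Replace $Q$ by $Q[y_1,\dots,y_r]$, mapping to $B$ by $y_i\mapsto0$, and replace $R$ by the quotient $\Sym_R(L)$ of $R[y_1,\dots,y_r]=\Sym_R(L\oplus L')$. The new conormal module is an extension of the pullback of $L'$ by the pullback of $L$. We may therefore assume that $L$ is free.

Let $I=\ker(P\to B)$. We have $\fa\subseteq I+t^NP$, so $\fa=(\fa\cap I)+t^NP$. Choose $g_1,\dots,g_n\in\fa\cap I$ lifting a basis of $L$. The image of $\fa$ in $P/(g,t^N)$ is a finitely generated idempotent ideal. It is thus generated by an idempotent, which is the image of some $\eta\in\fa\cap I$. We invert $1-\eta$, which maps to $1$ in both $R$ and $B$.

We have now arranged that $\fa=(g,t^N)$, that $g$ maps to zero in $B$, and that the $dg_i$ are linearly independent in every fiber of $F\otimes R$.

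\emph{Step 3: the algebra $W$.}
As $J\subseteq\fa$, we can write $f=ag+t^Nb$, with $a$ an $m\times n$ matrix and $b$ a column over $P$. Let $G$ be an $n\times m$ matrix over $P$ that lifts $(\partial_kg_i)_{i,k}$. Applying the $\partial_k$ gives $E\equiv aG\pmod\fa$.

Take columns $z$ of $n$ variables and $w$ of $m$ variables, and put
\[
\gamma=g-t^{c+1}(t^{c+1}z+Gw).
\]
Modulo $(\gamma)$, every element of $\fa$ is divisible by $t^{c+1}$. So there is a matrix $\epsilon$ over $P[z,w]$ with $E-aG\equiv t^{c+1}\epsilon\pmod\gamma$. Put
\[
h=w+t(az+t^eb-\epsilon w),\qquad v=(E-t^c)w.
\]
Modulo $(\gamma)$ we have
\begin{align*}
f&\equiv t^{2c+2}az+t^{c+1}aGw+t^{2c+2+e}b,\\
t^{c+1}v&\equiv t^{c+1}aGw+t^{2c+2}\epsilon w-t^{2c+1}w.
\end{align*}
Subtracting gives
\begin{equation}\label{E:key}
f-t^{c+1}v\equiv t^{2c+1}h\pmod\gamma.
\end{equation}

Let $W_0=P[z,w]/(\gamma,h)$. In $B$ we have $f=0$ and $g=0$, so $t^Nb=0$, and hence $t^eb=0$. Therefore $z=w=0$ defines a $P$-algebra map $W_0\to B$.

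In $W_0$ we have $f=t^{c+1}v$, and so by \eqref{E:matrix}
\[
t^cf=Ef=t^{c+1}(E^2-t^cE)w.
\]
Thus the finitely generated ideal $t^cJW_0$ is contained in $(w)\cdot t^cJW_0$. By Nakayama's lemma, it is killed by an element that maps to $1$ in $B$.

\emph{Step 4: the Jacobian.}
Let $\fq$ be a prime of $B$, with residue field $\kappa$. We claim that the $n+m$ components of $d\gamma$ and $dh$ are linearly independent in
\[
(F\otimes\kappa)\oplus\kappa^n\,dz\oplus\kappa^m\,dw.
\]
If $t\in\fq$, then $d\gamma=dg$ and $dh=dw$, and $\fq$ lies over a prime of $R$. The claim then follows from Step 2.

If $t\notin\fq$, then \eqref{E:key} allows us to replace $dh$ by
\[
d(f-t^{c+1}v)=df-t^{c+1}(E-t^c)\,dw.
\]
These $m$ vectors are independent. Indeed, a row $\lambda$ that kills them satisfies $\lambda E=0$, by pairing with the $\partial_k$, and also $\lambda(E-t^c)=0$. They do not involve $dz$, whereas the $dz$-component of $d\gamma$ is $-t^{2c+2}dz$. This proves the claim.

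We may thus choose $u\in W_0$, mapping to $1$ in $B$, such that $W=W_0[1/u]$ has the following two properties.
\begin{enumerate}[label=(\roman*)]
\item $JW=t^{c+1}(v)$ and $t^{2c+1}v=0$.
\item With $\overline W=W/JW$, the map
$(d\gamma,dh)\colon\overline W^{n+m}\to(F\otimes\overline W)\oplus\overline W^{n+m}$
is split injective.
\end{enumerate}

\emph{Step 5: $W$ is a chart.}
The algebra $\overline W$ is finitely presented over $Q$. By Lemma~\ref{L:fp}, it is enough to split an extension $C\to W$, with kernel $M$. Since $J^2=0$, we may filter $M$ and assume that $JM=0$. Let $\fJ\subseteq C$ be the preimage of $JW$. Then $\fJ M=0$ and $\fJ^2\subseteq M$. Put $\overline C=C/\fJ^2$.

The map $P\times_W\overline C\to Q$ has square-zero kernel. By Lemma~\ref{L:basic}\eqref{LI:lift}, the map $P\to W$ therefore lifts to $\overline C$. Lifting $z$ and $w$, we get a map $P[z,w]\to\overline C$ that sends the components of $\gamma$ and $h$ into the $\overline W$-module $M/\fJ^2$. By (ii), we can add a derivation so that they are sent to zero. This gives a section $\sigma\colon W\to\overline C$.

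It remains to show that $\fJ^2=0$. Let $v'$ be a column over $C$ that lifts $\sigma(v)$. By (i), we have $\fJ=t^{c+1}(v')+M$ and $t^{2c+1}(v')\subseteq\fJ^2$. Hence
\[
\fJ^2=t^{2c+2}(v')^2\subseteq t(v')\,\fJ^2.
\]
The ideal $t(v')$ is nilpotent, because $t^{c+1}(v')\subseteq\fJ$. So $\fJ^2=0$.
\end{proof}

\section{Formal neighborhoods}\label{S:formal}
In this section $A$ is noetherian, and Definition~\ref{D:eff}(a) holds whenever $R/J$ is of finite type over $A$. An \emph{\'etale cover} of a ring is a faithfully flat \'etale algebra over it. The first lemma is the hull construction of Schlessinger \cite{Sch}, carried out along an affine scheme. It does not use effectivity.

\begin{lemma}\label{L:hull}
Let $B$ be an $X$-algebra of finite type. There is a tower of $X$-algebras $\dots\to P_1\to P_0=B$ whose limit $\widehat P$ is noetherian and satisfies $P_n=\widehat P/J^{n+1}$, where $J=\ker(\widehat P\to B)$. It has the following properties.
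\begin{enumerate}
\item\label{LI:sec} A surjection of $X$-algebras $C\to P_n$ has a section if $\ker(C\to B)^{n+1}=0$.
\item\label{LI:versal} If $C'\to C$ is a surjection between thickenings of $B$, then every map $P_n\to C$ over $B$ lifts to a map $P_m\to C'$ for some $m\geq n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct the $P_n$ so that \eqref{LI:sec} holds and so that $P_{n+1}$ maps over $P_n$ to every extension of $P_n$ by a $B$-module. Property \eqref{LI:versal} then follows by filtering the kernel of $C'\to C$. Let $P_1\to B$ be a presentation, so that \eqref{LI:sec} is Lemma~\ref{L:basic}\eqref{LI:lift}.

Given $P_n$ with $n\geq1$, choose a presentation $C\to P_n$, with kernel $K$, and let $I=\ker(C\to B)$. Replace $C$ by $C/IK$. It still maps to every extension of $P_n$ by a $B$-module, and $I^{n+1}\subseteq K$. By \eqref{LI:sec}, the map $C/I^{n+1}\to P_n$ has a section. Put $P_{n+1}=C\times_{C/I^{n+1}}P_n$ and $I'=\ker(P_{n+1}\to B)$. Since $I=I'+K$ and $IK=0$, the kernel of $P_{n+1}\to P_n$ is $I^{n+1}=I'^{n+1}$. Also $I'^{n+2}=0$.

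To check \eqref{LI:sec} for $P_{n+1}$, let $D\to P_{n+1}$ be a surjection such that $I_D=\ker(D\to B)$ satisfies $I_D^{n+2}=0$. Choose a section of $D/I_D^{n+1}\to P_n$. Its preimage in $D$ is an extension of $P_n$ by a $B$-module, so we get a map $P_{n+1}\to D$ over $P_n$. The composite $P_{n+1}\to D\to P_{n+1}$ is the identity on $P_n$, hence on $I'/I'^2$, hence on $I'^{n+1}$. So it is an automorphism.

The statements about $\widehat P$ follow from \cite[$0_{\mathrm I}$.7.2.7--8]{EGA}.
\end{proof}

Effectivity enters the proof of Theorem~\ref{MT:charts} only through the next lemma.

\begin{lemma}\label{L:versal}
Let $B$ be an $X$-algebra of finite type. After replacing $B$ by an \'etale cover, there is a surjection $Q\to B$ of $X$-algebras of finite type with the following property. For every tower $(D_n)$ of thickenings of $B$ with surjective transition maps, there are compatible maps $Q\to D_n$ over $B$.
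\end{lemma}
\begin{proof}
Apply Definition~\ref{D:eff}(a) to the tower of Lemma~\ref{L:hull}. We get an \'etale cover $R$ of $(\widehat P,J)$ and an $X$-algebra structure on $R$ compatible with those on the rings $R/J^{n+1}R$. Put $\widetilde B=R/JR$. By (L), there is a map $Q\to R$ from an $X$-algebra of finite type such that $Q\to\widetilde B$ is surjective.

Let $(D_n)$ be a tower of thickenings of $\widetilde B$. Applying Lemma~\ref{L:hull}\eqref{LI:versal} to the tower $(B\times_{\widetilde B}D_n)$ gives compatible maps $P_{m(n)}\to D_n$. These extend uniquely, over $\widetilde B$, to the \'etale $P_{m(n)}$-algebras $R/J^{m(n)+1}R$. Now compose with $Q\to R$.
\end{proof}

We will construct charts over subquotients $A'$ of $A$, but the induction requires them to come from $X$-algebras over $A$. The following lemma provides this.

\begin{lemma}\label{L:global}
Let $Q\to B$ be a map of $X$-algebras, with $B$ of finite type. Let $A'$ be a subquotient of $A$. Let $W'$ be a $Q\otimes A'$-algebra of finite type over $A'$, with a surjection of $Q$-algebras $W'\to B\otimes A'$. Then there is a surjection $W\to B$ of $X$-algebras of finite type such that $W\otimes A'\cong W'$ as $X$-algebras.
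\end{lemma}
\begin{proof}
Write $A'=S^{-1}(A/I)$ and $B'=B\otimes A'$. The ring $D=B\times_{B'}W'$ is a $Q$-algebra, hence an $X$-algebra, and it surjects onto $B$. Let $W\subseteq D$ be a finitely generated subalgebra that surjects onto $B$. Then $IW=IB\times0$, so $W/IW$ embeds in $(B/IB)\times_{B'}W'$. The localization of the latter ring at $S$ is $W'$. For large $W$ we thus have $W\otimes A'=W'$, and by (L) the $X$-algebra structure of $D$ descends to $W$.
\end{proof}

\begin{lemma}\label{L:relglue}
Let $A'$ be a subquotient of $A$ and let $t\in A'$. Let $Q\to B$ be a surjection of $X$-algebras of finite type such that $Q\otimes A'[1/t]$ is a chart of $X_{A'[1/t]}$. Suppose that for every $N$ there are a $Q$-algebra $R_N$ that is a chart of $X_{A'/t^N}$ and a $Q$-algebra map $R_N\to B\otimes A'/t^N$. Then there is a surjection $W\to B$ of $X$-algebras of finite type such that $W\otimes A'$ is a chart of $X_{A'}$.
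\end{lemma}
\begin{proof}
Let $P\to Q$ be a presentation. Apply Proposition~\ref{P:glue} to $X_{A'}$, the presentation $P\otimes A'$ and the noetherian ring $B\otimes A'$. Then apply Lemma~\ref{L:global} to $P\to B$.
\end{proof}

\begin{definition}
A subquotient $A'$ of $A$ is \emph{good} if for every $X$-algebra $B$ of finite type there are an \'etale cover $\widetilde B$ of $B$ and a surjection $Q\to\widetilde B$ of $X$-algebras of finite type such that $Q\otimes A'$ is a chart of $X_{A'}$.
\end{definition}

Note that $B$ and $Q$ are of finite type over $A$, not over $A'$. To start the induction we use the following result \cite[Lem.~2.11]{AHHR}, which is proved by the method of Conrad and de Jong \cite{CdJ}.

\begin{quote}
\emph{Let $Q$ be an excellent ring and $I\subseteq Q$ an ideal. Let $R$ be a noetherian $Q$-algebra, complete along an ideal $J$, such that $Q/I=R/J$ and $Q\to R/J^2$ is surjective. Then there is a $Q$-algebra $W$ of finite type with $W/I^2W\cong R/J^2$ as $Q$-algebras and $\gr_IW\cong\gr_JR$ as graded $Q/I$-modules.}
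\end{quote}

\begin{proposition}\label{P:artin}
Every artinian subquotient $A'$ of $A$ is good.
\end{proposition}
\begin{proof}
Let $B$ be given. After an \'etale cover, choose $Q\to B$ as in Lemma~\ref{L:versal}. Let $(P_n)$ be the tower of Lemma~\ref{L:hull} for the $X_{A'}$-algebra $B'=B\otimes A'$. The tower $(B\times_{B'}P_n)$ yields compatible maps of $X$-algebras $Q\to P_n$, and so a ring map $Q\otimes A'\to\widehat P$.

The ring $Q\otimes A'$ is excellent. Adjoin variables to it that map to generators of $J$, and apply the quoted result. We get a $Q\otimes A'$-algebra $W'$ of finite type, with an ideal $I$, such that $W'/I^2=P_1$ and $\gr_IW'\cong\gr_J\widehat P$.

By Lemma~\ref{L:hull}\eqref{LI:versal}, the identification $P_1=W'/I^2$ lifts to a map of $X$-algebras $P_n\to W'/I^{n+1}$ for each $n\geq1$. On graded pieces this map gives surjections between isomorphic finitely generated $B'$-modules. So it is an isomorphism.

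Let $\fm\supseteq I$ be a maximal ideal and let $C\to W'$ be an extension by $\kappa(\fm)$. The ring $C$ is noetherian. Let $I_C\subseteq C$ be the preimage of $I$. By the Artin--Rees lemma, $I_C^{n+1}\cap\kappa(\fm)=0$ for large $n$. Then $C$ is the pullback of $C/I_C^{n+1}\to P_n$, which splits by Lemma~\ref{L:hull}\eqref{LI:sec}.

By Lemma~\ref{L:basic}\eqref{LI:open}, the algebra $W'[1/u]$ is a chart of $X_{A'}$ for some $u\equiv1\pmod I$. We conclude by Lemma~\ref{L:global}.
\end{proof}

\section{Algebraicity}\label{S:main}
For the next two lemmas we keep the assumptions of Section~\ref{S:formal}. We will repeatedly use that if $Q\to B$ is surjective, then an \'etale cover of $Q$ induces one of $B$ by base change.

\begin{lemma}\label{L:MV}
Let $A'$ be a subquotient of $A$ and let $t\in A'$. If $A'/t$ and $A'[1/t]$ are good, then so is $A'$.
\end{lemma}
\begin{proof}
Let $B$ be an $X$-algebra of finite type. We are free to replace $B$ by an $X$-algebra of finite type that surjects onto an \'etale cover of $B$. As $A'/t$ is good, we may assume that $R_1=B\otimes A'/t$ is a chart of $X_{A'/t}$. After a further \'etale cover, choose $Q_1\to B$ as in Lemma~\ref{L:versal}.

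By Lemma~\ref{L:thicken}, $R_1$ lifts to a chart $R_N$ of $X_{A'/t^N}$. By formal smoothness, $R_N\to R_1$ lifts to a map $R_N\to B\otimes A'/t^N$. This map is an isomorphism modulo $t$, so it is a thickening. Hence $Q_1$ maps over $B$ to the thickening $B\times_{B\otimes A'/t^N}R_N$. In this way $R_N\to B\otimes A'/t^N$ becomes a map of $Q_1$-algebras, for every $N$.

As $A'[1/t]$ is good, there is a surjection $Q\to\widetilde Q_1$ onto an \'etale cover of $Q_1$ such that $Q\otimes A'[1/t]$ is a chart. Base change $B$ and the $R_N$ along $Q_1\to\widetilde Q_1$, and apply Lemma~\ref{L:relglue}.
\end{proof}

\begin{lemma}\label{L:Zar}
Let $A'$ be a subquotient of $A$. If every local ring of $A'$ is good, then so is $A'$.
\end{lemma}
\begin{proof}
Let $B=Q_0$ be given. We construct surjections $Q_r\to\dots\to Q_1\to Q_0$ and elements $a_i\in A'$ such that $Q_i\otimes A'[1/a_i]$ is a chart for $i\geq1$.

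Suppose that this is done up to $Q_i$, and that $(a_1,\dots,a_i)$ lies in a prime $\fp$. Since $A'_\fp$ is good, there is a surjection from some $Q_{i+1}$ onto an \'etale cover of $Q_i$ such that $Q_{i+1}\otimes A'_\fp$ is a chart. Base change the whole chain to this cover. Lemma~\ref{L:spread} provides $a_{i+1}\notin\fp$.

As $A'$ is noetherian, we eventually have $(a_1,\dots,a_r)=A'$. Replacing the $a_i$ by multiples, we may assume that their sum is $1$.

Put $s_j=a_j+\dots+a_r$. By descending induction on $j$, we find surjections $W_j\to Q_j$ such that $W_j\otimes A'[1/s_j]$ is a chart. Take $W_r=Q_r$. Given $W_{j+1}$, apply Lemma~\ref{L:relglue} to $W_{j+1}\to Q_j$, with the subquotient $A''=A'[1/s_j]$ and $t=s_{j+1}$. We can take $R_N=Q_j\otimes A''/t^N$, because $a_j=s_j-t$ is a unit in $A''/t^N$. Since $s_1=1$, the surjection $W_1\to B$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT:charts}]
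By Lemma~\ref{L:pres}, the assumptions of Section~\ref{S:formal} hold. We must show that $A$ is good.

First we show that every subquotient $A'$ of finite dimension is good, by induction on the dimension. By Lemma~\ref{L:Zar}, we may assume that $A'$ is local. If it has dimension zero, apply Proposition~\ref{P:artin}. Otherwise choose $t$ in the maximal ideal and outside every minimal prime. Both $A'/t$ and $A'[1/t]$ have smaller dimension, so Lemma~\ref{L:MV} applies.

The local rings of $A$ have finite dimension, so $A$ is good by Lemma~\ref{L:Zar}. All the \'etale covers in the argument originate in Lemma~\ref{L:versal}, which proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT:noeth}]
We first prove necessity, over an arbitrary ring and for all adic pairs. Conditions (S), (L) and (H) are standard \cite{Hall}. For $x\in X(B)$ and a square-zero extension of $B$ by $M$, the obstruction to lifting $x$, the lifts and their automorphisms are governed by $\mathrm{Ext}^i(\mathsf Lx^*L_{X/A},M)$ for $i=1,0,-1$ \cite[Thm.~1.5 and Rem.~1.7]{Ols}. These groups commute with products in $M$, which gives ($\Pi$).

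Given a formal object over $(R,J)$, its restriction to $R/J$ lifts, on an \'etale cover, to an affine scheme $U$ that is smooth over $X$. By smoothness the lift extends compatibly to all orders. As $U$ is affine, we obtain a map $\Spec R'\to U$, where $R'$ is the corresponding \'etale cover of $(R,J)$. This proves Definition~\ref{D:eff}(a). For (b), apply (a) to the algebraic space $\Isom(x,y)$ over $R$, and to the equalizer of two of its sections.

For sufficiency, assume first that the diagonal of $X$ is representable. A chart $\Spec W\to X$ is then representable, locally of finite presentation and formally smooth, so it is smooth. By (L) and Theorem~\ref{MT:charts}, every point of $X$ is in the image of a chart. Hence $X$ is algebraic.

In general, (L) reduces the representability of the diagonal to that of $\Isom(x,y)$, where $x,y\in X(B)$ and $B$ is of finite type. This functor satisfies the hypotheses of the theorem over $B$. Indeed, (S), (L), (H) and ($\Pi$) are stable under fiber products, and local effectivity follows from Definition~\ref{D:eff}(b) for $X$. Passing to $\Isom$ twice, we reach subfunctors of affine schemes, whose diagonals are isomorphisms. So the result follows from three applications of the previous paragraph.
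\end{proof}

The hypothesis on stabilizers in Theorem~\ref{MT:general} is used in the following lemma.

\begin{lemma}\label{L:affstab}
Let $Y$ be a quasi-separated algebraic stack with affine stabilizers, locally of finite presentation over a ring $A$. Then every finitely presented $Y$-algebra $B$ is a quotient of a chart.
\end{lemma}
\begin{proof}
We may assume that $Y$ is quasi-compact. Then $Y$ and $B$ descend to a finitely generated subring of $A$, and we can arrange that the stabilizers remain affine \cite[Thm.~2.8]{HRgroups}. So assume that $A$ is finitely generated over $\mathbb Z$.

If $(R,J)$ is an adic pair with $R/J$ of finite type, then $R$ is a quotient of a completion of a polynomial ring over $\mathbb Z$, and is therefore excellent \cite{KS}. For such a pair, and a noetherian stack $Y$ with affine stabilizers, $Y(R)\to\varprojlim Y(R/J^n)$ is an equivalence \cite[Cor.~1.5]{HRtann}. Now apply Theorem~\ref{MT:charts}, with no \'etale cover.
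\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT:general}]
Suppose that $X$ is algebraic. It is clearly locally bounded. It has Mayer--Vietoris gluing because Milnor squares of affine schemes are pushouts among quasi-separated algebraic stacks \cite[Thm.~1.8]{AHHR}. The other conditions were checked in the previous proof.

Conversely, assume the conditions. Call a point of $X$ \emph{algebraic} if it lies in the image of a chart. Charts are smooth over $X$, so these points form an open set, and we must show that it is everything. The conditions pass to open substacks. So we may assume that $X$ is bounded, or that the primes of $A$ satisfy the descending chain condition.

Suppose that some point is not algebraic. Then the set of primes of $A$ lying under such points has a minimal element. This is clear under the chain condition. If $X$ is bounded, then the set is the image of some $\Spec T\to\Spec A$, and a minimal prime of $\ker(A\to T)$ will do.

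We localize at this prime, which is harmless by Lemma~\ref{L:spread}. So $(A,\fm)$ is local, there is a non-algebraic point $x$ over $\fm$, and $X_{A[1/t]}$ is an algebraic stack for every $t\in\fm$.

The proof of Theorem~\ref{MT:charts} applies to $X_{A/\fm}$, so $x$ lies in the image of a chart of $X_{A/\fm}$. By Lemma~\ref{L:spread}, it lies in the image of a chart of $X_{A/(t_1,\dots,t_r)}$ for some $t_i\in\fm$. We remove the $t_i$ one at a time. After passing to a quotient of $A$, it is enough to prove the following: if $t\in\fm$ and $x$ is in the image of a chart $R_1$ of $X_{A/t}$, then $x$ is algebraic.

Lemma~\ref{L:thicken} gives charts $R_n$ of $X_{A/t^n}$ with $R_{n+1}/t^n=R_n$. The limit $R$ is $t$-adically complete, and $R/t^nR=R_n$ \cite[Tag 09B8]{Stacks}. After passing to an \'etale cover, $R$ is an $X$-algebra compatibly with the $R_n$. Choose a finitely presented $X$-algebra $Q_0$ and a map $Q_0\to R$ such that $Q_0\to R_1$ is surjective.

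By Lemma~\ref{L:affstab}, there is a surjection $C\to Q_0[1/t]$ from a chart of $X_{A[1/t]}$. Put
\[
D=Q_0\times_{Q_0[1/t]}C.
\]
Then $D[1/t]=C$, and $t$ acts bijectively on the kernel of the surjection $D\to Q_0$. By Mayer--Vietoris gluing, $D$ is an $X$-algebra compatibly with $Q_0$ and $C$.

Since $D[1/t]$ is finitely presented, $D$ is a filtered colimit of finitely presented algebras $Q$ with $Q[1/t]=C$. By (L), we can choose one that is an $X$-algebra and surjects onto $Q_0$. Apply Proposition~\ref{P:glue} to this $Q$, with $B=R_1$ and the $Q$-algebras $R_N$. We obtain a chart $W$ of $X$ with a map $W\to R_1$. So $x$ is algebraic, which is the desired contradiction.
\end{proof}

\end{document}
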